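\documentclass{amsart}
\usepackage{amssymb}
\input xy
\xyoption{all}
\newenvironment{theorem}[2][Theorem]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}\hskip \labelsep {\bfseries #2}]}{\end{trivlist}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}

\title[Kunz's theorem in characteristic zero]{Kunz's theorem in characteristic zero and descent of formal smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a noetherian local domain $R$ with residue field $k$ is regular as soon as $\Tor_n^R(k,R^+)=0$ for one $n\geq 1$, where $R^+$ is the absolute integral closure. In characteristic zero this answers a question of Bhatt, Iyengar and Ma. The result follows from a descent theorem for Andr\'e-Quillen homology with non-noetherian target and a single vanishing Tor module. The same theorem gives a form of the Andr\'e-Radu criterion for formal smoothness that is valid in all characteristics. In the second part we show that $R^+$ also detects the complete intersection property.
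\end{abstract}

\maketitle

Kunz \cite{Ku} proved that a noetherian ring of characteristic $p>0$ is regular exactly when its Frobenius endomorphism is flat. This paper provides a substitute for the Frobenius that exists in every characteristic: the extraction of roots inside a reduced ring. We prove one descent result (Theorem \ref{core}, with its relative form Theorem \ref{square}) and combine it with an elementary property of roots (Proposition \ref{roots}). We begin with the applications.\\

\noindent\emph{A. Kunz's theorem in characteristic zero.} For a domain $R$, let $R^+$ be the integral closure of $R$ in an algebraic closure of its fraction field. Let $(R,\m,k)$ be an excellent local domain. Bhatt, Iyengar and Ma \cite{BIM}, extending work of Aberbach and Li \cite{AL}, showed that the vanishing of one module $\Tor_n^R(k,R^+)$, $n\geq1$, forces $R$ to be regular if $R$ has characteristic $p$, or has mixed characteristic and dimension at most three. The restriction on the dimension can be removed by means of \cite{Bh}. These proofs use the Frobenius and Cohen-Macaulay properties of $R^+$, neither of which is available over $\mathbb{Q}$. In \cite{BIM} it is asked whether the statement remains true in equal characteristic zero. Patankar \cite{Pa} proved it for graded rings of dimension two; see also \cite{AP}. We answer the question, with no assumption on characteristic, dimension or excellence.

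\begin{theorem}{\ref{plus}.}
For a noetherian local domain $(R,\m,k)$ the following are equivalent:\\*
(i) $R$ is regular.\\*
(ii) $\Tor_n^R(k,R^+)=0$ for some $n\geq1$.\\*
(iii) $\Ext^n_R(k,R^+)=0$ for some $n>\dim R$.\\*
(iv) $\Tor_n^R(k,M)=0$ for some $n\geq 1$ and some $R^+$-module $M\neq\m M$.\\*
(v) Every module-finite extension domain of $R$ has finite projective dimension over $R$.
\end{theorem}

\noindent\emph{B. Algebras with roots and perfectoid algebras.} We say that a ring \emph{has roots} if it is reduced and there is an integer $r\geq2$ such that each of its elements is an $r$-th power. Perfect rings of characteristic $p$ and the rings $R^+$ are examples. By \cite{BIM}, a noetherian local ring of residue characteristic $p$ is regular if it has a perfectoid algebra $C\neq\m C$ of finite flat dimension. Theorem \ref{algebras} shows that one vanishing Tor module suffices, and that $C$ may also be any algebra with roots, in any characteristic.\\

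\noindent\emph{C. The Andr\'e-Radu theorem without Frobenius.} Radu \cite{Ra} and Andr\'e \cite{An2} characterized regular homomorphisms in characteristic $p$ by the flatness of the relative Frobenius. Majadas \cite{Ma} obtained the descent half of their theorem from a general statement on squares of noetherian local rings, and extended it to contracting endomorphisms. The following version needs no endomorphism.

\begin{theorem}{\ref{relplus}.}
Let $u:(A,\m,k)\to(B,\n,l)$ be a flat local homomorphism of noetherian local domains, with $k$ perfect or $l|k$ finitely generated. Choose compatible closures $A^+\subset B^+$ and let $\tilde l$ be the residue field of $B^+$ at a maximal ideal. If $\Tor_n^{A^+\otimes_AB}(\tilde l,B^+)=0$ for some $n\geq1$, then $u$ is formally smooth. The converse holds if $k$ has positive characteristic.
\end{theorem}

The method goes back to Avramov \cite{Av}, whose theorem says that a local homomorphism $R\to C$ of noetherian local rings of finite flat dimension induces an injection $H_2(R,l,l)\to H_2(C,l,l)$ in Andr\'e-Quillen homology. Rodicio \cite{Ro} applied it to the Frobenius, and Majadas \cite{Ma}, \cite{Ma2} to other maps that vanish on $H_2$. Alvite, Barral and Majadas \cite{ABM} treated non-noetherian targets, among them perfectoid rings, under a hypothesis of finite flat dimension. Christensen, Iyengar and Marley \cite{CIM} showed that, for an arbitrary module, the vanishing of $\Tor_n^R(k,-)$ propagates upwards when $n\geq\dim R$; our Lemma \ref{gap} is related to their use of local cohomology. Two things are new here. The descent theorem holds under the vanishing of one Tor module of any positive degree. And $H_2(C,l,l)=0$ for every local ring $C$ with roots, including those of characteristic zero.

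The second section treats complete intersections: a noetherian local domain is a complete intersection if and only if $R^+$ has finite complete intersection flat dimension (Corollary \ref{ciplus}). This extends to all characteristics the Frobenius criterion of Blanco and Majadas \cite{BM}. The standard facts that we use are stated in an Appendix.

\section{Formal smoothness}

Rings are commutative, and local rings are not assumed to be noetherian. A complex is \emph{nonnegative} if it is zero in negative homological degrees. Let $D$ be a local ring with residue field $k$ and let $l$ be a field extension of $k$. An element of $\Tor_2^D(k,l)$ is \emph{decomposable} if it is a sum of products of elements of $\Tor_1^D(k,l)$. By Appendix 4 and 5, $H_2(D,l,l)$ is naturally the quotient of $\Tor_2^D(k,l)$ by the decomposable elements.

\begin{thm}\label{core}
Let $(D,\mathfrak d,k)\to(C,\mathfrak c,l)$ be a local homomorphism of local rings, and let $R$ be a noetherian local quotient ring of $D$. Let $M$ be a nonnegative complex of $C$-modules such that\\*
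(i) $H_0(M)\otimes_Cl\neq0$.\\*
(ii) $\Tor_n^D(k,M)=0$ for some $n\geq1$.

Then every element of $H_2(D,l,l)$ that vanishes in $H_2(C,l,l)$ also vanishes in $H_2(R,l,l)$.
\end{thm}

We need three lemmas. For a family $\mathbf y$ of elements of $\mathfrak c$, let $K(\mathbf y)$ be its Koszul complex over $C$. It has an augmentation $K(\mathbf y)\to l$, which is a morphism of DG algebras.

\begin{lem}\label{lift}
Suppose that $\eta\in\Tor_2^D(k,l)$ has decomposable image in $\Tor_2^C(l,l)$. Then there is a finite family $\mathbf y$ in $\mathfrak c$ such that $\eta$ lies in the image of $\Tor_2^D(k,K(\mathbf y))$.
\end{lem}

\begin{proof}
Let $K$ be the Koszul complex on the family of all elements of $\mathfrak c$, and let $N$ be the kernel of $K\to l$. Then $H_0(N)=0$, and $H:=H_1(N)=H_1(K)$ is annihilated by $\mathfrak c$. Hence $\Tor_0^C(l,N)=0$, and both $\Tor_1^C(l,N)=l\otimes_CH$ and $\Tor_1^D(k,N)=k\otimes_DH$ are equal to $H$. We obtain a commutative diagram with exact rows
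$$
\xymatrix{ \Tor_2^D(k,K) \ar[r]\ar[d] & \Tor_2^D(k,l) \ar[r]\ar[d] & H \ar@{=}[d] \\
\Tor_2^C(l,K) \ar[r] & \Tor_2^C(l,l) \ar[r] & H. }
$$
The homomorphism of algebras $\Tor^C(l,K)\to\Tor^C(l,l)$ is surjective in degree one, because $\Tor_0^C(l,N)=0$. So its image contains the decomposable elements of degree two. Therefore $\eta$ goes to zero in $H$ and comes from $\Tor_2^D(k,K)$. Finally, $K$ is the filtered union of the complexes $K(\mathbf y)$ with $\mathbf y$ finite.
\end{proof}

\begin{lem}\label{powers}
Let $\eta$ and $\mathbf y$ be as in Lemma \ref{lift}, and assume that the image $\bar\eta$ of $\eta$ in $\Tor_2^R(k,l)$ is not decomposable. Let $\lambda:M\to l$ be a nonzero morphism of complexes of $C$-modules. Then the homomorphism
$$\Tor_{2j}^D(k,K(\mathbf y)\otimes_CM)\longrightarrow\Tor_{2j}^R(k,l)$$
induced by $\lambda$ and the augmentation is nonzero for every $j\geq 1$.
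\end{lem}

\begin{proof}
Let $X$ be a Tate resolution of $k$ over $D$, let $X'$ be the acyclic closure of $k$ over $R$, and choose a morphism $X\to X'$ of DG algebras with divided powers (Appendix 8). It induces a morphism
$$\pi:X\otimes_DK(\mathbf y)\longrightarrow X'\otimes_Rl=\Tor^R(k,l)$$
that preserves divided powers. The equality holds because $X'$ is minimal.

Let $z$ be a cycle of degree two in $X\otimes_DK(\mathbf y)$ whose class lifts $\eta$. Then $\pi(z)=\bar\eta$. Since $\bar\eta$ is not decomposable, some degree two variable $T$ of $X'$ occurs in $\bar\eta$ with a coefficient $c\neq0$. The coefficient of $T^{(j)}$ in the divided power $\bar\eta^{(j)}$ is $c^j$, so $\bar\eta^{(j)}\neq0$.

Choose $m\in M_0$ with $\lambda(m)=1$. It is a cycle because $M$ is nonnegative. Also $z^{(j)}$ is a cycle, since $d(z^{(j)})=z^{(j-1)}dz$. The class of $z^{(j)}\otimes m$ is sent to $\bar\eta^{(j)}$.
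\end{proof}

The next lemma is what allows us to work with a single vanishing Tor module.

\begin{lem}\label{gap}
Let $(R,\m,k)$ be a noetherian local ring, $S$ an $R$-algebra, and $S\to l$ a homomorphism to a field with $\m l=0$. Let $U$ be a nonnegative complex of $S$-modules with $\Tor_n^R(k,U)=0$ for some $n\geq1$. Then every morphism $U\to l$ of complexes of $S$-modules factors through a complex $U'$ of $S$-modules such that $\Tor_i^R(k,U')=0$ for all $i\geq n$.
\end{lem}

\begin{proof}
Write $(-)^\vee=\Hom_R(-,E)$, where $E$ is the injective hull of $k$ over $R$. Let $\check C=(R\to\bigoplus_iR_{x_i}\to\cdots)$ be the \v Cech complex on generators $x_i$ of $\m$. For a cochain complex $Z$ in degrees $\geq0$, let $\tau Z$ be the subcomplex
$$Z^0\to\cdots\to Z^{n-1}\to\ker d^n\to0.$$
We define
$$U'=\big(\tau(\check C\otimes_RU^\vee)\big)^\vee .$$
This is a complex of $S$-modules. The projection $\check C\to R$ gives an $S$-linear morphism $U\to U^{\vee\vee}\to U'$, natural in $U$.

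Applied to $l$, this construction yields the inclusion of $l$-vector spaces $l\to l^{\vee\vee}$, because $\check C\otimes_Rl^\vee=l^\vee$. Choose an $l$-linear retraction of this inclusion. By naturality, the given morphism is the composite $U\to U'\to l^{\vee\vee}\to l$.

Now let $I$ be a minimal injective resolution of $U^\vee$ over $R$ (Appendix 9). We have
$$\Hom_R(k,I^n)=\Ext_R^n(k,U^\vee)=\Tor_n^R(k,U)^\vee=0,$$
and so $\Gamma_\m I^n=0$. Since $\check C\otimes_RU^\vee$ is quasi-isomorphic to $\Gamma_\m I$, its truncation is quasi-isomorphic over $R$ to the complex of injective modules $\Gamma_\m I^0\to\cdots\to\Gamma_\m I^{n-1}$. The dual of an injective $R$-module is flat. Thus $U'$ is quasi-isomorphic over $R$ to a complex of flat modules in degrees $0,\dots,n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Suppose the conclusion fails. Then there is an $\eta\in\Tor_2^D(k,l)$ whose image in $\Tor_2^C(l,l)$ is decomposable and whose image in $\Tor_2^R(k,l)$ is not. Take $\mathbf y=y_1,\dots,y_r$ as in Lemma \ref{lift}. By (i) there is a nonzero $C$-linear morphism $\lambda:M\to l$.

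Regard $M$ as a complex over the polynomial ring $D[Y]=D[Y_1,\dots,Y_r]$, with $Y_i$ acting as $y_i$. Choose a quasi-isomorphism $P\to M$, where $P$ is a nonnegative complex of free $D[Y]$-modules. Put $S=R[Y]$ and $U=R\otimes_DP$. Then
$$\Tor_n^R(k,U)=H_n(k\otimes_DP)=\Tor_n^D(k,M)=0.$$
The morphism $\lambda$ induces an $S$-linear morphism $U\to l$, where the $Y_i$ act on $l$ as zero. It factors through a complex $U'$ as in Lemma \ref{gap}.

Write $K(Y;-)$ for the Koszul complex on $Y_1,\dots,Y_r$. The homomorphism of Lemma \ref{powers} is the composite
\begin{align*}
\Tor_{2j}^D(k,K(\mathbf y)\otimes_CM)&\cong\Tor_{2j}^D(k,K(Y;P))\to\Tor_{2j}^R(k,K(Y;U))\\
&\to\Tor_{2j}^R(k,K(Y;U'))\to\Tor_{2j}^R(k,l).
\end{align*}
The complex $K(Y;U')$ has a finite filtration whose quotients are copies of $U'$ shifted by at most $r$. Hence $\Tor_{2j}^R(k,K(Y;U'))=0$ when $2j\geq n+r$. This contradicts Lemma \ref{powers}.
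\end{proof}

\begin{cor}\label{absolute}
Let $(R,\m,k)\to(C,\mathfrak c,l)$ be a local homomorphism with $R$ noetherian. Let $M$ be a nonnegative complex of $C$-modules with $H_0(M)\otimes_Cl\neq0$ and $\Tor_n^R(k,M)=0$ for some $n\geq1$. Then $H_2(R,l,l)\to H_2(C,l,l)$ is injective. In particular, if this homomorphism is zero, then $R$ is regular.
\end{cor}

\begin{proof}
Take $D=R$ in Theorem \ref{core} and use Appendix 4 and 6.
\end{proof}

The relative form is deduced by the diagram chase of \cite[Theorem 1]{Ma}, with Theorem \ref{core} in the place of Avramov's theorem.

\begin{thm}\label{square}
Let
$$
\xymatrix{ (A,\m,k) \ar[r]^u \ar[d] & (B,\n,l) \ar[d] \\
(\tilde A,\tilde\m,\tilde k) \ar[r] & (\tilde B,\tilde\n,\tilde l) }
$$
be a commutative square of local homomorphisms, with $A$ and $B$ noetherian. Let $D$ be the localization of $\tilde A\otimes_AB$ at the contraction of $\tilde\n$. Assume:\\*
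(i) $\Tor_i^A(\tilde A,B)=0$ for all $i>0$.\\*
(ii) $H_1(A,B,\tilde l)\to H_1(\tilde A,\tilde B,\tilde l)$ is zero.\\*
(iii) There is a proper ideal $\mathfrak a$ of $\tilde A$ such that $D/\mathfrak aD$ is noetherian and $\Tor_i^A(\tilde A/\mathfrak a,B)=0$ for all $i>0$.\\*
(iv) $\Tor_n^D(\tilde l,M)=0$ for some $n\geq1$ and some $\tilde B$-module $M\neq\tilde\n M$.

Then $u$ is formally smooth.
\end{thm}

\begin{proof}
Put $R=D/\mathfrak aD$. By (i), (iii) and Appendix 1 and 2, the natural maps
$$H_1(A,B,\tilde l)\to H_1(\tilde A,D,\tilde l)\to H_1(\tilde A/\mathfrak a,R,\tilde l)$$
are isomorphisms. Let $\xi\in H_1(\tilde A,D,\tilde l)$. By (ii) it vanishes in $H_1(\tilde A,\tilde B,\tilde l)$. So it is the image of some $\zeta\in H_2(D,\tilde B,\tilde l)$ under the connecting map of the Jacobi-Zariski sequence of $\tilde A\to D\to\tilde B$.

Let $\eta$ be the image of $\zeta$ in $H_2(D,\tilde l,\tilde l)$. The sequence of $D\to\tilde B\to\tilde l$ shows that $\eta$ vanishes in $H_2(\tilde B,\tilde l,\tilde l)$. As $\tilde l$ is a nonzero vector space over the residue field of $D$, condition (iv) lets us apply Theorem \ref{core}. Hence $\eta$ vanishes in $H_2(R,\tilde l,\tilde l)$. In the commutative square of connecting maps
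$$
\xymatrix{ H_2(D,\tilde l,\tilde l) \ar[r]\ar[d] & H_1(\tilde A,D,\tilde l) \ar[d]^{\simeq} \\
H_2(R,\tilde l,\tilde l) \ar[r] & H_1(\tilde A/\mathfrak a,R,\tilde l) }
$$
the upper arrow sends $\eta$ to $\xi$. Thus $\xi=0$. We conclude that $H_1(A,B,\tilde l)=0$, and Appendix 7 applies.
\end{proof}

\begin{rem}
(a) The case $\mathfrak a=0$, $M=\tilde B$ contains \cite[Theorem 1]{Ma}. If $u$ is flat we may take $\mathfrak a=\tilde\m$, and then only the closed fiber of $\tilde A\to D$ has to be noetherian.

(b) Condition (iii) cannot be omitted. Take $A=\mathbb F_p(t)$ and let $B=\tilde A=\tilde B$ be its perfect closure. The maximal ideal of $D=B\otimes_AB$ equals its square, so $\Tor_1^D(B,B)=0$. But $u$ is not formally smooth.
\end{rem}

\noindent\emph{Applications}\\

All the applications rest on the following computation.

\begin{prop}\label{roots}
Let $C$ be a reduced ring, $r\geq2$ an integer, and $I$ an ideal such that every element of $I$ is the $r$-th power of an element of $I$. Then the multiplication map $I\otimes_CI\to I$ is bijective. Equivalently,
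$$\Tor_1^C(C/I,C/I)=\Tor_2^C(C/I,C/I)=0.$$
\end{prop}

\begin{proof}
The two Tor modules are the cokernel and the kernel of the multiplication map. Clearly $I=I^2$, so the map is surjective. For $a,b,c\in I$ we have
$$ab\otimes c=a\otimes bc=ac\otimes b=c\otimes ab.$$
Since $I=I^2$, it follows that $x\otimes y=y\otimes x$ for all $x,y\in I$. Consequently, if $\alpha,\beta\in I$, a tensor $\alpha^i\beta^j\otimes\alpha^{i'}\beta^{j'}$ with $i+j>0$ and $i'+j'>0$ depends only on $i+i'$ and $j+j'$. Setting $t(\alpha)=\alpha\otimes\alpha^{r-1}$, we get
$$\alpha^r\otimes\beta^r=t(\alpha\beta),\qquad t(\alpha)-t(\beta)=(\alpha-\beta)\otimes\sum_{i=0}^{r-1}\alpha^i\beta^{r-1-i}.$$
By the first identity, the pure tensors are exactly the elements $t(\alpha)$. By the second, they form a subgroup. Hence every element of $I\otimes_CI$ is of the form $t(\alpha)$. If its image $\alpha^r$ is zero, then $\alpha=0$ because $C$ is reduced.
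\end{proof}

\begin{cor}\label{vanishing}
Let $\q$ be a prime ideal of a ring $C$, with residue field $l$. Assume that $C$ has roots, or that $C$ is perfectoid for a prime number $p\in\q$. Then $\Tor_i^{C_\q}(l,l)=0$ for $i=1,2$. In particular, $\q C_\q=\q^2C_\q$ and $H_2(C_\q,l,l)=0$.
\end{cor}

\begin{proof}
If $C$ has roots, so does $C_\q$, and Proposition \ref{roots} applies to its maximal ideal. If $C$ is perfectoid, the ideal $J=\sqrt{pC}$ is flat, $J=J^2$, and $C/J$ is perfect \cite[Section 3]{BIM}. Then $J\otimes_Cl=0$, so $\Tor_i^C(C/J,l)=0$ for $i>0$. Therefore $\Tor^C(l,l)=\Tor^{C/J}(l,l)$, and we are in the first case.
\end{proof}

\noindent\emph{A. Kunz's theorem in characteristic zero.}

For integral algebras, the vanishing of $H_2$ can be brought down to a finite subalgebra.

\begin{lem}\label{finite}
Let $(R,\m,k)$ be a noetherian local ring, $C$ an integral $R$-algebra that has roots, and $\q$ a maximal ideal of $C$. There is a module-finite $R$-subalgebra $C'\subset C$ such that
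$$H_2(R,l',l')\to H_2(C'_{\q'},l',l')$$
is zero, where $\q'=\q\cap C'$ and $l'=C'/\q'$.
\end{lem}

\begin{proof}
The local ring $C_\q$ is the filtered colimit of the rings $C'_{\q'}$, and Tor commutes with filtered colimits. By Corollary \ref{vanishing}, the finite dimensional space $\Tor_2^R(k,k)$ therefore maps to zero in $\Tor_2^{C'_{\q'}}(l',l')$ for some $C'$. Now extend scalars to $l'$.
\end{proof}

\begin{thm}\label{integral}
Let $(R,\m,k)$ be a noetherian local ring, $C$ an integral $R$-algebra that has roots, and $M$ a $C$-module. Each of the following conditions implies that $R$ is regular:\\*
(i) $M\neq\m M$ and $\Tor_n^R(k,M)=0$ for some $n\geq1$.\\*
(ii) $\Ext_R^s(k,M)\neq0$ and $\Ext_R^n(k,M)=0$ for some $s<n$.
\end{thm}

\begin{proof}
(i) We allow $M$ to be a nonnegative complex with $L:=H_0(M)/\m H_0(M)\neq0$. Choose a maximal ideal $\q$ of $C$ with $L_\q\neq0$, and take $C'$ as in Lemma \ref{finite}. The module $L_{\q'}$ is nonzero and is annihilated by a power of $\q'$. Hence $H_0(M_{\q'})\otimes_{C'}l'\neq0$. Moreover $\Tor_n^R(k,M_{\q'})=\Tor_n^R(k,M)_{\q'}=0$. Corollary \ref{absolute}, applied to $R\to C'_{\q'}$, shows that $R$ is regular.

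(ii) Take $s$ minimal. With the notation of the proof of Lemma \ref{gap}, put $Z=\check C\otimes_RM$. Then $\Ext_R^i(k,Z)=\Ext_R^i(k,M)$ for all $i$, and the cohomology modules of $Z$ are $\m$-power torsion. So the first nonzero one is $H^s(Z)$, and $\Hom_R(k,H^s(Z))\neq0$. Shifting $Z^\vee$ by $s$ and truncating, we get a nonnegative complex $N$ of $C$-modules with
$$k\otimes_RH_0(N)=\Hom_R(k,H^s(Z))^\vee\neq0,\qquad \Tor_{n-s}^R(k,N)=\Ext^n_R(k,M)^\vee=0.$$
The proof of (i) applies to $N$.
\end{proof}

\begin{thm}\label{plus}
For a noetherian local domain $(R,\m,k)$ the following are equivalent:\\*
(i) $R$ is regular.\\*
(ii) $\Tor_n^R(k,R^+)=0$ for some $n\geq1$.\\*
(iii) $\Ext^n_R(k,R^+)=0$ for some $n>\dim R$.\\*
(iv) $\Tor_n^R(k,M)=0$ for some $n\geq 1$ and some $R^+$-module $M\neq\m M$.\\*
(v) Every module-finite extension domain of $R$ has finite projective dimension over $R$.
\end{thm}

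\begin{proof}
Condition (i) implies (iii) and (v), since a regular local ring has global dimension $\dim R$. Under (v), the ring $R^+$ is a filtered union of modules of projective dimension at most $\dim R$, so (ii) holds. As $R^+\neq\m R^+$, (ii) implies (iv).

The ring $R^+$ has roots, so (iv) implies (i) by Theorem \ref{integral}(i). Finally, $R^+\neq\m R^+$ gives $\Ext^s_R(k,R^+)\neq0$ for some $s\leq\dim R$ (Appendix 9). So (iii) implies (i) by Theorem \ref{integral}(ii).
\end{proof}

\noindent\emph{B. Algebras with roots and perfectoid algebras.}

\begin{thm}\label{algebras}
Let $(R,\m,k)$ be a noetherian local ring and $C$ an $R$-algebra with $C\neq\m C$. Assume that $C$ has roots, or that $k$ has characteristic $p>0$ and $C$ is perfectoid for $p$. If $\Tor_n^R(k,C)=0$ for some $n\geq1$, then $R$ is regular.
\end{thm}

\begin{proof}
Choose a prime $\q\supset\m C$. Apply Corollaries \ref{absolute} and \ref{vanishing} to $R\to C_\q$, with $M=C_\q$.
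\end{proof}

\begin{rem}
Reducedness is essential in the definition of a ring with roots. Adjoining square roots formally and passing to the colimit gives, over any ring, a faithfully flat algebra in which every element is a square.
\end{rem}

\noindent\emph{C. The Andr\'e-Radu theorem without Frobenius.}

\begin{thm}\label{relative}
In the square of Theorem \ref{square}, let $u$ be flat. Suppose that each of $\tilde A$ and $\tilde B$ is the localization of a ring at a prime ideal as in Corollary \ref{vanishing}, that $\tilde k$ is perfect, and that $D/\tilde\m D$ is noetherian. If $\Tor_n^D(\tilde l,\tilde B)=0$ for some $n\geq1$, then $u$ is formally smooth.
\end{thm}

\begin{proof}
Only condition (ii) of Theorem \ref{square} needs checking. We have exact sequences
$$H_1(\tilde A,\tilde k,\tilde l)\to H_1(\tilde A,\tilde l,\tilde l)\to H_1(\tilde k,\tilde l,\tilde l),$$
$$H_2(\tilde B,\tilde l,\tilde l)\to H_1(\tilde A,\tilde B,\tilde l)\to H_1(\tilde A,\tilde l,\tilde l).$$
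In the first one the outer terms vanish, because $\tilde\m=\tilde\m^2$ and $\tilde k$ is perfect. In the second one the left term vanishes by Corollary \ref{vanishing}. So $H_1(\tilde A,\tilde B,\tilde l)=0$.
\end{proof}

The noetherian hypothesis is automatic when $u$ is essentially of finite type. Thus Theorem \ref{relative} includes a perfectoid form of the Andr\'e-Radu descent. For absolute integral closures it gives the following.

\begin{thm}\label{relplus}
Let $u:(A,\m,k)\to(B,\n,l)$ be a flat local homomorphism of noetherian local domains, with $k$ perfect or $l|k$ finitely generated. Choose compatible closures $A^+\subset B^+$ and let $\tilde l$ be the residue field of $B^+$ at a maximal ideal. If $\Tor_n^{A^+\otimes_AB}(\tilde l,B^+)=0$ for some $n\geq1$, then $u$ is formally smooth. The converse holds if $k$ has positive characteristic.
\end{thm}

\begin{proof}
Let $\tilde B$ and $\tilde A$ be the localizations of $B^+$ and $A^+$ at the given maximal ideal and at its contraction. The field $\tilde k$ is an algebraic closure of $k$, and the hypothesis localizes to $\Tor_n^D(\tilde l,\tilde B)=0$. To apply Theorem \ref{relative} we must show that $R=D/\tilde\m D$ is noetherian.

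The ring $R$ is the filtered colimit, along flat local homomorphisms, of noetherian localizations $R_{k'}$ of the rings $k'\otimes_kB/\m B$, where $k'$ runs through the finite subextensions of $\tilde k|k$. The quotient $R/\n R$ is a local ring of $\tilde k\otimes_kl$. It is a field if $k$ is perfect, and it is noetherian if $l|k$ is finitely generated. So the maximal ideal of $R$ is finitely generated, and it is extended from $R_{k'}$ for all large $k'$. By faithful flatness, the later transition maps also extend maximal ideals to maximal ideals. Such a colimit is noetherian \cite[0$_{III}$10.3.1.3]{EGA}.

Conversely, let $u$ be formally smooth and let $k$ have characteristic $p>0$. Then $H_1(\tilde k,R,\tilde l)=H_1(A,B,\tilde l)=0$. The Jacobi-Zariski sequence of $\tilde k\to R\to\tilde l$ gives $H_2(R,\tilde l,\tilde l)=0$, so $R$ is regular.

Next, $\tilde k$ has finite flat dimension over $\tilde A$; we recall the argument from \cite{AH} and \cite{BIM}. The ideal $\sqrt{p\tilde A}$ is a directed union of principal ideals of a domain, hence flat, and the quotient by it is perfect. In a perfect ring, the radical of a principal ideal is flat and the quotient is again perfect. Since $\tilde\m=\sqrt{\m\tilde A}$, we reach $\tilde k$ in finitely many such steps.

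By flat base change, $R$ has finite flat dimension over $D$. As $R$ is regular, so does $\tilde l$. Hence $\Tor_n^{A^+\otimes_AB}(\tilde l,-)=0$ for large $n$.
\end{proof}

\begin{rem}
In characteristic zero we do not know whether the converse in Theorem \ref{relplus} holds, nor whether $H_i(R^+,l,l)$ vanishes for $i\geq3$ at a residue field $l$ of $R^+$.
\end{rem}

\section{Complete intersection}

A \emph{quasi-deformation} of a noetherian local ring $R$ is a diagram $R\to R'\leftarrow Q$ of noetherian local rings, where the first map is flat and local and the second is surjective with kernel generated by a regular sequence. An $R$-module $M$ has \emph{finite complete intersection flat dimension} if $R'\otimes_RM$ has finite flat dimension over $Q$ for some quasi-deformation (see \cite{SW}). For finitely generated modules this is the finiteness of the complete intersection dimension of \cite{AGP}.

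Maps of noetherian rings that vanish on $H_2$ were used in \cite{Ma2} to detect complete intersections. The argument below allows a non-noetherian target and places no condition on the closed fiber of $R\to R'$. We first record a small variant of the theorem of Ferrand and Vasconcelos, with the same proof \cite[Theorem 2.2.8]{BH}.

\begin{lem}\label{FV}
Let $I$ be a proper ideal of finite projective dimension in a noetherian local ring $P$. If $I/I^2\cong(P/I)^c\oplus N$ with $N$ cyclic or zero, then $I$ is generated by a regular sequence.
\end{lem}

\begin{proof}
We may assume $I\neq0$. Then $I$ contains a nonzerodivisor, since it has a finite free resolution. If $c=0$, the ideal is principal and we are done.

Let $c>0$ and let $\rho:I\to P/I$ be the first coordinate. By prime avoidance there is a nonzerodivisor $a\in I$ such that $\rho(a)$ is a unit. Then $\rho$ splits the inclusion of $(a)/aI\cong P/I$ in $I/aI$. So $I/(a)$ is a direct summand of $I/aI$ and has finite projective dimension over $P/(a)$. Its conormal module is isomorphic to $(P/I)^{c-1}\oplus N$, and we conclude by induction.
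\end{proof}

\begin{thm}\label{ci}
Let $(R,\m,k)\to(C,\mathfrak c,l)$ be a local homomorphism with $R$ noetherian, such that $H_2(R,l,l)\to H_2(C,l,l)$ is zero. Let $M\neq\mathfrak cM$ be a $C$-module. Assume that there is a quasi-deformation $R\to R'\leftarrow Q$ such that
$$\Tor_n^Q(k',R'\otimes_RM)=0$$
for some $n\geq1$, where $k'$ is the residue field of $Q$. Then $R$ is a complete intersection.
\end{thm}

\begin{proof}
Let $C'$ be the localization of $R'\otimes_RC$ at a prime lying over the maximal ideals of $R'$ and $C$, and let $E$ be its residue field. The module $M'=C'\otimes_CM$ satisfies $M'\otimes_{C'}E\neq0$ and $\Tor_n^Q(k',M')=0$. Corollary \ref{absolute}, applied to $Q\to C'$ and to the flat map $R\to R'$, shows that $\alpha$ and $\beta\gamma$ are injective in the following diagram with exact row:
$$
\xymatrix{ & H_2(R,E,E) \ar[d]^{\alpha} & \\
H_2(Q,E,E) \ar[r]^{\gamma} & H_2(R',E,E) \ar[r]^{\delta}\ar[d]^{\beta} & H_1(Q,R',E) \\
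& H_2(C',E,E). & }
$$
The composite $\beta\alpha$ is zero, since it factors through $H_2(R,E,E)\to H_2(C,E,E)$. So the images of $\alpha$ and $\gamma$ meet trivially, and $\delta\alpha$ is injective.

This last property is unchanged by completion (Appendix 5 and 6). We may therefore assume that $R$, $R'$ and $Q$ are complete. Write $R=P/I$ with $P=\Lambda[[x_1,\dots,x_e]]$, where $e$ is the embedding dimension of $R$, and $\Lambda$ is $k$ in residue characteristic zero and a Cohen ring for $k$ otherwise. The map $P\to R'$ lifts to $P\to Q$ \cite[0$_{IV}$19.8.6]{EGA}. If $J$ is the kernel of $Q\to R'$, then $\delta\alpha$ factors as
$$H_2(R,E,E)\to I\otimes_PE\to J\otimes_QE.$$

Let $\m_P$ be the maximal ideal of $P$. The exact sequence
$$0\to H_2(R,k,k)\to I/\m_PI\to\m_P/\m_P^2\to\m/\m^2\to0$$
shows that $H_2(R,k,k)$ has codimension at most one in $I/\m_PI$, because $\dim P\leq e+1$. Let $g_1,\dots,g_c\in I$ lift a basis of this subspace. Their images in the free $R'$-module $J/J^2$ are part of a basis. Hence the map $R^c\to I/I^2$ that they define becomes split injective after tensoring with $R'$. By faithful flatness it is split injective already, and its cokernel is cyclic or zero. Lemma \ref{FV} finishes the proof.
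\end{proof}

\begin{cor}\label{ciplus}
For a noetherian local domain $R$ the following are equivalent:\\*
(i) $R$ is a complete intersection.\\*
(ii) $R^+$ has finite complete intersection flat dimension over $R$.\\*
(iii) Every module-finite extension domain of $R$ has finite complete intersection dimension over $R$.
\end{cor}

\begin{proof}
If (i) holds, there is a quasi-deformation $R\to\hat R\leftarrow Q$ with $Q$ regular, which gives (ii) and (iii).

Let $\q$ be a maximal ideal of $R^+$. If (ii) holds, apply Theorem \ref{ci} with $C=M=R^+_\q$, using Corollary \ref{vanishing}. If (iii) holds, apply it with $C=M=C'_{\q'}$, where $C'\subset R^+$ is given by Lemma \ref{finite}. In both cases the required vanishing of Tor follows by localization.
\end{proof}

\appendix
\section{Standard results used in the proofs}

We write $H_n(A,B,W)$ for the Andr\'e-Quillen homology of an $A$-algebra $B$ with coefficients in a $B$-module $W$. Rings are arbitrary unless stated otherwise.\\

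1. If $W$ is a module over a localization of $B$, then $H_n(A,B,W)$ does not change when $B$ is replaced by that localization and $A$ by a compatible one \cite[4.59, 5.27]{An}.\\

2. If $\Tor_i^A(A',B)=0$ for all $i>0$, then $H_n(A,B,W)=H_n(A',A'\otimes_AB,W)$ for every $A'\otimes_AB$-module $W$ \cite[4.54]{An}.\\

3. Homomorphisms $A\to B\to C$ and a $C$-module $W$ give the natural Jacobi-Zariski exact sequence \cite[5.1]{An}
$$\cdots\to H_{n+1}(B,C,W)\to H_n(A,B,W)\to H_n(A,C,W)\to H_n(B,C,W)\to\cdots$$

4. For a field extension $l|k$ we have $H_n(k,l,-)=0$ for $n\geq2$, and also for $n=1$ if the extension is separable \cite[Chapter VII]{An}. Hence $H_2(D,l,l)=H_2(D,k,l)=H_2(D,k,k)\otimes_kl$ for any homomorphism $D\to k$.\\

5. If $B=A/I$, there are natural isomorphisms \cite[Chapters VI and XV]{An}
$$H_1(A,B,W)=I\otimes_AW,\qquad H_2(A,B,W)=\frac{\Tor_2^A(B,W)}{\Tor_1^A(B,B)\cdot\Tor_1^A(B,W)}.$$

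6. A noetherian local ring $(R,\m,k)$ is regular if and only if $H_2(R,k,k)=0$, and $H_n(R,k,k)=H_n(\hat R,k,k)$ for all $n$ \cite[6.25, 10.18]{An}.\\

7. A local homomorphism $A\to B$ of noetherian local rings is formally smooth for the maximal adic topology if and only if $H_1(A,B,W)=0$ for one, equivalently every, field extension $W$ of the residue field of $B$ \cite[3.20, 16.17]{An}.\\

8. The residue field of a local ring $D$ has a Tate resolution: a free resolution which is a DG algebra with divided powers, obtained from $D$ by adjoining exterior and divided power variables, possibly infinitely many in each degree. For a local homomorphism $D\to R$, the induced map of residue fields lifts to a morphism of Tate resolutions that preserves divided powers. If $R$ is noetherian, adjoining as few variables as possible in each degree gives the acyclic closure, and this is a minimal free resolution (Gulliksen, Schoeller). See \cite[Chapter 1]{GL} and \cite[Section 6]{Av2}.\\

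9. Let $(R,\m,k)$ be a noetherian local ring. A cochain complex $Z$ in degrees $\geq0$ has a minimal injective resolution $I$ in degrees $\geq0$, and $\Hom_R(k,I)$ has zero differential. The $\m$-power torsion subcomplex $\Gamma_\m I$ consists of injective modules and is quasi-isomorphic to $\check C\otimes_RZ$. If a module $M$ satisfies $M\neq\m M$, then $\Ext_R^s(k,M)\neq0$ for some $s\leq\dim R$, as one sees from the Koszul complex on a system of parameters. See \cite{FI} and \cite{CIM}.

\begin{thebibliography}{99}

\bibitem{AH} I. M. Aberbach, M. Hochster, \emph{Finite Tor dimension and failure of coherence in absolute integral closures}, J. Pure Appl. Algebra 122 (1997).

\bibitem{AL} I. M. Aberbach, J. Li, \emph{Asymptotic vanishing conditions which force regularity in local rings of prime characteristic}, Math. Res. Lett. 15 (2008).

\bibitem{ABM} S. Alvite, N. G. Barral, J. Majadas, \emph{Formally regular rings and descent of regularity}, preprint.

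\bibitem{An} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Springer, 1974.

\bibitem{An2} M. Andr\'e, \emph{Homomorphismes r\'eguliers en caract\'eristique $p$}, C. R. Acad. Sci. Paris 316 (1993).

\bibitem{AP} M. Asgharzadeh, S. Patankar, \emph{Remarks on some homological problems regarding infinite integral extensions}, arXiv:2608.09473.

\bibitem{Av} L. L. Avramov, \emph{Descente des d\'eviations pour les homomorphismes locaux et g\'en\'eration des id\'eaux de dimension projective finie}, C. R. Acad. Sci. Paris 295 (1982).

\bibitem{Av2} L. L. Avramov, \emph{Infinite free resolutions}, in Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998.

\bibitem{AGP} L. L. Avramov, V. N. Gasharov, I. V. Peeva, \emph{Complete intersection dimension}, Publ. Math. IH\'ES 86 (1997).

\bibitem{Bh} B. Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.

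\bibitem{BIM} B. Bhatt, S. B. Iyengar, L. Ma, \emph{Regular rings and perfect(oid) algebras}, Comm. Algebra 47 (2019).

\bibitem{BM} A. Blanco, J. Majadas, \emph{Sur les morphismes d'intersection compl\`ete en caract\'eristique $p$}, J. Algebra 208 (1998).

\bibitem{BH} W. Bruns, J. Herzog, \emph{Cohen-Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem{CIM} L. W. Christensen, S. B. Iyengar, T. Marley, \emph{Rigidity of Ext and Tor with coefficients in residue fields of a commutative noetherian ring}, Proc. Edinb. Math. Soc. 62 (2019).

\bibitem{FI} H.-B. Foxby, S. Iyengar, \emph{Depth and amplitude for unbounded complexes}, Contemp. Math. 331 (2003).

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III$_1$ and IV$_1$}, Publ. Math. IH\'ES 11 (1961) and 20 (1964).

\bibitem{GL} T. H. Gulliksen, G. Levin, \emph{Homology of local rings}, Queen's Papers in Pure and Applied Mathematics 20, 1969.

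\bibitem{Ku} E. Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. 91 (1969).

\bibitem{Ma} J. Majadas, \emph{A descent theorem for formal smoothness}, arXiv preprint, 2012.

\bibitem{Ma2} J. Majadas, \emph{Some homological criteria for regular, complete intersection and Gorenstein rings}, arXiv preprint.

\bibitem{Pa} S. Patankar, \emph{Vanishing of Tors of absolute integral closures in equicharacteristic zero}, Trans. Amer. Math. Soc. Ser. B 11 (2024).

\bibitem{Ra} N. Radu, \emph{Une classe d'anneaux noeth\'eriens}, Rev. Roumaine Math. Pures Appl. 37 (1992).

\bibitem{Ro} A. G. Rodicio, \emph{On a result of Avramov}, Manuscripta Math. 62 (1988).

\bibitem{SW} S. Sather-Wagstaff, \emph{Complete intersection dimensions and Foxby classes}, J. Pure Appl. Algebra 212 (2008).

\end{thebibliography}

\end{document}
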